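\documentclass[aps,pre,onecolumn,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Sharp state dependence of Hopfield network inference from a single trajectory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A fully connected Hopfield network of $N$ neurons is inferred from $M$ snapshots of one Glauber trajectory, which need not equilibrate. At every positive temperature and memory load, we prove that a polynomial-time estimator has mean squared error at most of order $1/M+f/[N\log^2(M/N)]$, where $f$ is the excess free energy per neuron of the sampled state. Order $N$ snapshots are therefore necessary and sufficient from any initial condition, and state transitions are not needed. The first term is the rate for independent equilibrium samples. The second term is sharp: at high load and low temperature there are valleys in which no estimator does better. The error is controlled by the number of frozen neurons.
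\end{abstract}

\maketitle

\section{Introduction}

In the inverse Ising problem, the couplings of a network are reconstructed from records of its activity. The theory usually treats these records as independent equilibrium samples. A simulation or a neural recording supplies snapshots of a single trajectory instead, and at low temperature the trajectory may never leave one free energy valley. Huang~\cite{Huang} examined this situation numerically for the glassy phase of the Hopfield network~\cite{Hopfield,AGS}. With susceptibility propagation, confined trajectories gave a large error that hardly depended on the valley, while trajectories with state transitions gave a much smaller one. This leaves open whether the data from one valley actually lack the information.

Mean-field methods have since been adapted to systems with several states~\cite{BRZZ,NB,DRT}, and pseudolikelihood~\cite{Besag} was found to perform well at low temperature~\cite{AE}. The rigorous results that we know do not cover the problem. Jayakumar, Lokhov, Misra and Vuffray~\cite{JLMV} proved that couplings can be learned from independent samples of a metastable distribution. Learning from a Glauber trajectory without mixing was established in Refs.~\cite{BGS,GM,GMM}, provided that the individual updates or flips are observed. These guarantees deteriorate at least exponentially in $\max_i\sum_j|J_{ij}|$, which is of order $\sqrt N$ for the Hopfield network. For dense couplings, Chandrasekaran and Klivans~\cite{CK} learned the Sherrington--Kirkpatrick (SK) model at every fixed temperature from polynomially many independent equilibrium samples. Daskalakis, Kandiros and Yao~\cite{DKY} obtained a nearly optimal rate for couplings of bounded operator norm, from independent samples and under a modified log-Sobolev inequality, which implies fast mixing.

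Here we treat dense couplings, low temperature, correlated snapshots and an arbitrary initial state together. We bound the inference error in terms of the excess free energy of the sampled state, and we prove matching lower bounds. A single valley of nearly equilibrium free energy gives the same rate as independent sampling of all valleys. A high-lying valley still determines the network, but the error may then decrease only logarithmically with the length of the record.

Section~\ref{sec:model} defines the network, the data and the estimator. Section~\ref{sec:results} states, discusses and proves the results. Section~\ref{sec:conc} concludes.

\section{Hopfield network, its sampling and its inference}
\label{sec:model}

Let $\Xi=(\xi_i^\mu)$ be an $N\times P$ matrix of independent uniform signs, with rows $\xi_i$ and load $\alpha=P/N$. The couplings are $J_{ii}=0$ and
\begin{equation}
J_{ij}=\frac1N\sum_{\mu=1}^P\xi_i^\mu\xi_j^\mu+\eta_{ij}\qquad(i\ne j).
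\end{equation}
The \emph{pure} network has $\eta=0$. We also allow independent, symmetrically distributed synaptic noise $\eta_{ij}=\eta_{ji}$ with $|\eta_{ij}|\le N^{-1/2}$. At inverse temperature $\beta$ we write
\[
\theta=\beta J,\qquad \Pi(\sigma)\propto e^{\sigma^T\theta\sigma/2},\qquad x_i=(\theta\sigma)_i,\qquad s_i=\sech^2x_i,
\]
for $\sigma\in\{\pm1\}^N$. The Euclidean, operator and Frobenius norms are $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $\alpha$ and $\beta$.

For a suitable $K_0=K_0(\alpha)\ge\alpha$, the event $\cG=\{\|\Xi\|^2\le K_0N,\ \|\eta\|\le K_0\}$ has probability at least $1-Ce^{-cN}$~\cite{Ver}. On $\cG$ we have $\|\theta\|\le K:=\max(1,2\beta K_0)$.

A Glauber update picks a uniformly random neuron $i$ and flips it with probability $(1-\sigma_i\tanh x_i)/2$. We record snapshots $\sigma^1,\dots,\sigma^M$ separated by $\tau N$ updates, where $\tau\ge1$ is any integer. A bar denotes the average over snapshots, and $R=M/N$.

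Let $\sP$ be the law of the record when $\sigma^1\sim\Pi$. The actual law $\sQ$ of the record is arbitrary and may depend on the disorder. We measure its distance from $\sP$ by
\begin{equation}
D=\mathrm{KL}(\sQ\|\sP),\qquad f=\E D/N .
\end{equation}
Two cases are of main interest.
\begin{itemize}
\item If the dynamics runs freely from $\sigma^1\sim\nu$, then $D=\mathrm{KL}(\nu\|\Pi)$. This is $\beta$ times the free energy of $\nu$ above equilibrium. Since $D\le N(\log2+\|\theta\|)$, we have $f\le C$ for \emph{every} initial condition, including a quench.
\item If a stationary trajectory is conditioned to stay in one valley, an event of probability $p$, then $D\le\log(1/p)$.
\end{itemize}

The estimator uses whole snapshots and has three steps.
\begin{enumerate}
\item For each $i$, find $w^i$ that minimizes $\sum_t\ell_i(w;\sigma^t)$ to within $1$, over $|w|\le K$ with $w_i=0$. Here $\ell_i(w;\sigma)=\log(1+e^{-2\sigma_i\,w\cdot\sigma})$.
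\item Let $\hat H_i$ be the smallest number such that $|w^i\cdot\sigma|\le\hat H_i$ in at least $80\%$ of the snapshots. Sort the neurons by increasing $\hat H_i$, and write $j\prec i$ if $j$ comes first.
\item Form the matrix with entries $w^i_j\one\{j\prec i\}$, and rescale each column of norm above $K$ to norm $K$. Add the transpose to obtain $\hat\theta$, and set $\hat J=\hat\theta/\beta$.
\end{enumerate}
Step 1 is the usual pseudolikelihood method~\cite{Besag,AE} and consists of $N$ convex programs. Steps 2 and 3 read each coupling from the regression of the more strongly polarized of its two neurons. As in Ref.~\cite{Huang}, the inference error is
\[
\Delta^2=\frac{2}{N(N-1)}\sum_{i<j}(\hat J_{ij}-J_{ij})^2 .
\]
For the pure network the trivial guess $\hat J=0$ has $\E\Delta^2=\alpha/N$. Successful inference therefore means $N\Delta^2\ll1$.

\section{Results and discussions}
\label{sec:results}

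\subsection{Dependence of the error on the sampled state}

\begin{theorem}\label{thm:upper}
For all $\alpha,\beta>0$, all $\tau$, all laws $\sQ$ and $2\le R\le e^{\sqrt N}$, the estimator above satisfies
\begin{equation}\label{eq:main}
\E\Delta^2\le C\left[\frac1M+\frac{f}{N\log^2(M/N)}\right].
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:trap}
There are absolute constants $\alpha_0,b_0$ with the following property. Consider the pure network with $\alpha\ge\alpha_0$ and $\beta\sqrt\alpha\ge b_0$. Fix $\tau$, on which $c$ and $C$ may now depend. For large $N$ and $C\le R\le e^{c\sqrt N}$, there is a pattern-dependent set $\Omega$ of configurations such that the dynamics started from $\Pi(\cdot\,|\,\Omega)$ stays in $\Omega$ throughout the record with probability $1-o(1)$. For this dynamics every estimator, even one that sees all updates, has
\[
\E\Delta^2\ge\frac{c}{N\log^2(M/N)} .
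\]
\end{theorem}

\begin{proposition}\label{prop:lower}
(a) For the pure network, any estimator based on $M$ configurations, however they are generated, has $\E\Delta^2\ge\alpha/N-CM/N^2$.

(b) For each $M\ge N$ there is a noise law supported in $|\eta_{ij}|\le M^{-1/2}$ for which any estimator based on $M$ independent equilibrium samples has $\E\Delta^2\ge1/[(\beta^2+\pi^2)M]$.
\end{proposition}

These statements have three consequences.

First, $N\E\Delta^2\to0$ from any initial state as soon as $M/N\to\infty$ (for $R>e^{\sqrt N}$, discard the surplus snapshots). If $M/N\to0$, nothing asymptotically beats the trivial guess.

Second, confinement is harmless in itself. If a stationary trajectory is conditioned on a confinement event of probability $p\ge\exp(-NR^{-1}\log^2R)$, then $\E\Delta^2\le C/M$. By Proposition~\ref{prop:lower}(b), even independent sampling of all valleys improves on this by at most a constant factor. The weak noise in that statement is there to exclude estimators that round to the discrete Hebbian values.

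Third, the best attainable error does depend on the valley. In the regime of Theorem~\ref{thm:trap}, start from $\Pi(\cdot\,|\,\Omega)$ with probability $p$ and from $\Pi$ otherwise. Then $f\le Cp$ by convexity, and every estimator has $\E\Delta^2\ge cp/(N\log^2R)$. The second term of Eq.~(\ref{eq:main}) is thus sharp in both $f$ and $R$.

The mechanism is displayed by a bound that needs no randomness in the couplings. Put $g(x)=\min(1,e^{8|x|}/R)$, a soft indicator that a neuron is frozen.

\begin{proposition}\label{prop:det}
Let $\theta$ be any symmetric matrix with zero diagonal and $\|\theta\|\le K$, where $K\ge1$. For $2\le R\le e^{\sqrt N}$,
\begin{equation}\label{eq:det}
\E_\sQ\|\hat\theta-\theta\|_F^2\le C_K\Big[\E_\sQ\sum_i\overline{g(x_i)}+\frac{D\log R}{\sqrt R}\Big].
\end{equation}
\end{proposition}

Since $\sum_ix_i^2\le K^2N$, we always have $\sum_ig(x_i)\le N/\sqrt R+256K^2N/\log^2R$. Hence every Ising model of bounded operator norm, including the SK model, is learned from any initial state with $\E\|\hat\theta-\theta\|_F^2\le C_KN/\log^2R$.

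\subsection{Time averages without mixing}

In this subsection and the next, $\theta$ is fixed and constants depend only on $K$. Let $E_j$ be the conditional expectation under $\Pi$ given all spins except $\sigma_j$, and let $\cL=\sum_j(1-E_j)$. Functions act on $L^2(\Pi)$ by multiplication, and $\preceq$ is the order of quadratic forms.

We use the transfer operator approach to Chernoff bounds~\cite{Lezaud,LP}, but with the Dirichlet form in place of a spectral gap. The use of the Dirichlet form in the absence of mixing is in the spirit of Ref.~\cite{LMRRW}.

\begin{lemma}\label{lem:transfer}
We have $\E_\sP\exp\sum_tV(\sigma^t)\le1$ in each of the following cases:

(a) $V=G/4$, where $G\le1$ and $E_ie^G\le1$ for some $i$;

(b) $V=(A-4B)/(4b)$, where $0\le A,B\le b$ pointwise and $A\preceq B+b\cL$.
\end{lemma}

\begin{proof}
We first show that $e^V\preceq1+\cL$. In case (a), $z=e^V\le e^{1/4}$ satisfies
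\[
(2-z)(3+z^4)-4=(z-1)^2(2+z-z^3)\ge0 .
\]
Thus $E_i(2-z)^{-1}\le E_i(3+z^4)/4\le1$. By Cauchy--Schwarz, $(E_i\phi)^2\le E_i[(2-z)\phi^2]$ for every $\phi$, so $e^V\preceq2-E_i\preceq1+\cL$. In case (b),
\[
e^V\le\Big(1+\frac A{2b}\Big)\Big(1-\frac B{2b}\Big)\le1+\frac{A-B}{2b}\preceq1+\cL .
\]

The transition operator between snapshots is $T=(1-\cL/N)^{\tau N}$, and $0\preceq\cL\preceq N$. Inversion reverses the order, so $0\preceq T\preceq(1+\cL)^{-1}\preceq e^{-V}$. The expectation equals the $L^2(\Pi)$ inner product
\[
\big(e^{V/2},\,(e^{V/2}Te^{V/2})^{M-1}e^{V/2}\big)\le\Pi(e^V)\le1 .\qedhere
\]
\end{proof}

To verify the hypothesis of (b) we use a simple comparison. If $0\le A,B\le b$ and $\E A\le\E B$ under some probability measure, then
\begin{equation}\label{eq:compare}
\E A\phi^2\le2(\E\phi)^2\,\E B+2b\Var\phi\le4\,\E B\phi^2+6b\Var\phi .
\end{equation}

The next lemma says that thermal fluctuations probe every direction that involves active neurons. It uses the Hubbard--Stratonovich decomposition, as in Ref.~\cite{BB}.

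\begin{lemma}\label{lem:spread}
Fix $i$, and put $A_u=s_i\sum_js_ju_j^2$ and $B_u=s_i\min\{(u\cdot\sigma)^2,1\}$. If $|u|\le4K$, then $A_u\preceq C(B_u+\cL)$.
\end{lemma}

\begin{proof}
Let $\Theta=\theta+2KI$. Given $\sigma\sim\Pi$, draw a Gaussian vector $z$ with mean $\Theta\sigma$ and covariance $\Theta$. Given $z$, the spins are independent with fields $z_j$; we denote this product measure by $\av\cdot$. By the Efron--Stein inequality, and because conditioning reduces the mean variance,
\begin{equation}\label{eq:ES}
\E\Var(\phi\,|\,z)\le\sum_j\E\Var(\phi\,|\,z,\sigma_{-j})\le(\phi,\cL\phi).
\end{equation}

Fix $z$. Let $y=u\cdot\sigma$, with variance $v=\sum_ju_j^2\sech^2z_j$, and let $X=x_i-\av{x_i}$. For a vector $a$ with $|a|\le6K$, we have $\av{e^{a\cdot(\sigma-\av\sigma)}}\le e^{|a|^2/2}$. Tilting by this factor replaces $z$ by $z+a$. This multiplies $v$ by at most $C$, and shifts the mean of $y$ by at most $C\sum_j|a_ju_j|\sech^2z_j\le C\sqrt v$. Hence
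\[
\av{y^2e^{a\cdot(\sigma-\av\sigma)}}\le C\av{y^2}.
\]
Take $a=\pm2\theta_i\pm u$, where $\theta_i$ is row $i$ of $\theta$. Since $1+y^2\le4(1+\av y^2)\cosh(y-\av y)$, we obtain
\[
\av{y^2(1+y^2)e^{2|X|}}\le C(1+\av y^2)\av{y^2}.
\]
By Cauchy--Schwarz and $v\le16K^2$,
\[
\Big\langle e^{-2|X|}\frac{y^2}{1+y^2}\Big\rangle\ge c\,\frac{\av y^2+v}{1+\av y^2}\ge cv .
\]
Now $e^{-2|X|}\le s_i/\sech^2\av{x_i}\le e^{2|X|}$ and $\av{e^{2|X|}}\le C$, so $\av{s_iv}\le C\av{B_u}$.

Apply Eq.~(\ref{eq:compare}), average over $z$ and use Eq.~(\ref{eq:ES}). This gives $s_i\,\E[v|\sigma]\preceq C(B_u+\cL)$. Given $\sigma$, the difference $z_j-x_j$ is Gaussian with mean $2K\sigma_j$ and variance $2K$. Therefore $\E[v|\sigma]\ge c\sum_js_ju_j^2$.
\end{proof}

We also use the entropy inequality $\E_\sQ Y\le D+\log\E_\sP e^Y$. In particular,
\begin{equation}\label{eq:entropy}
\E_\sP e^Y\le1\quad\Longrightarrow\quad\E_\sQ(Y-\log R)_+\le D+1/R .
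\end{equation}

The same inequality makes our bounds uniform in $u$. This is the PAC-Bayesian method, with the heavy-tailed prior of Ref.~\cite{DT}. Let $\zeta$ have independent coordinates of density $(2/\pi)(1+\zeta_j^2)^{-2}$, which have mean $0$ and variance $1$. By Jensen's inequality and symmetry, a shift of one coordinate by $m$ has relative entropy
\[
2\,\E\log\frac{1+(\zeta_j+m)^2}{1+\zeta_j^2}\le2\log(1+m^2).
\]
Suppose that $\E_\sP e^{S(u)}\le1$ for each $u$, and fix $\delta>0$. Then $Y=\log\E_\zeta e^{S(\delta\zeta)}$ has $\E_\sP e^Y\le1$, and simultaneously for all $u$,
\begin{equation}\label{eq:PB}
\E_\zeta S(u+\delta\zeta)\le Y+2\sum_j\log(1+u_j^2/\delta^2).
\end{equation}

\subsection{Error in terms of frozen neurons}

We prove Proposition~\ref{prop:det}. Let $H_i$ be the smallest number such that $|x_i|\le H_i$ in at least $90\%$ of the snapshots, and let $a_{ij}=\overline{s_is_j}$. At least $10\%$ of the snapshots have $|x_i|\ge H_i$, and $\sech^2x\ge e^{-2|x|}$. Therefore
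\begin{equation}\label{eq:quant}
g(H_i)\le10\,\overline{g(x_i)},\qquad\sum_jH_j^2\le10K^2N,\qquad a_{ij}\ge0.8\,e^{-2H_i-2H_j}.
\end{equation}
In Steps 1--3 we fix $i$, and all vectors have vanishing $i$th coordinate. Put
\[
F(u)=\sum_t[\ell_i(\theta_i+u;\sigma^t)-\ell_i(\theta_i;\sigma^t)],\qquad\mathcal Q(u)=M\sum_ja_{ij}u_j^2 .
\]

\emph{Step 1: lower bound on $F$.} Let $L$ be the power of two in $[2\log R,4\log R)$, and let $l$ run over $1,2,4,\dots,L$. Class $1$ consists of the configurations with $|x_i|\le1$, and class $l\ge2$ of those with $l/2<|x_i|\le l$. Let $M_l$ be the number of snapshots in class $l$, and $F_l$ their contribution to $F$.

The function $G=\one_{\text{class }l}\,[\ell_i(\theta_i)-\ell_i(\theta_i+u)]/(3l)$ is at most $1$. The class does not depend on $\sigma_i$, and $e^{\ell_i(\theta_i)-\ell_i(\theta_i+u)}$ is a conditional likelihood ratio. So $E_ie^G\le1$ by Jensen's inequality, and Lemma~\ref{lem:transfer}(a) applies.

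Use Eq.~(\ref{eq:PB}) with $S=-F_l/(12l)$ and $\delta^2=e^{l/8}/M$. The loss has second derivative at most $1$ in $w\cdot\sigma$, so
\[
-F_l(u)\le\frac{NM_l}{2M}e^{l/8}+12\,lY_l+24\,l\sum_j\log(1+Me^{-l/8}u_j^2),
\]
where $\E_\sP e^{Y_l}\le1$. For $\kappa>0$ and $t\ge0$,
\begin{equation}\label{eq:log}
\log(1+t)\le\kappa t+(\log\kappa^{-1})_+ .
\end{equation}
Take $\kappa=\epsilon a_{ij}e^{l/16}$ with $0<\epsilon<1/e$. The sum over $l$ of $l\log(1+Me^{-l/8}u_j^2)$ is then at most $C\epsilon Ma_{ij}u_j^2+32\log^2(\epsilon a_{ij})$.

The snapshots with $|x_i|>L$ contribute to $-F$ at most
\[
Z_i=\sum_t\ell_i(\theta_i;\sigma^t)\one\{|x_i(\sigma^t)|>L\}.
\]
Let $\psi_i=e^{l/8}$ on class $l$, and $\psi_i=0$ when $|x_i|>L$. With Eq.~(\ref{eq:quant}) we get, for all $u$,
\begin{equation}\label{eq:step1}
-F(u)\le C\epsilon\,\mathcal Q(u)+C_\epsilon N(1+H_i)^2+N\overline{\psi_i}+Z_i+12\sum_llY_l .
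\end{equation}

\emph{Step 2: upper bound on $\mathcal Q$.} By Lemmas~\ref{lem:transfer}(b) and~\ref{lem:spread}, Eq.~(\ref{eq:PB}) applies to
\[
S(u)=cM\big(\overline{A_u}\,\one\{|u|\le4K\}-C\overline{B_u}\big).
\]
Take $\delta^2=1/M$ and $|u|\le2K$. The symmetric event $|\delta\zeta|\le2$ has probability at least $3/4$, and $A_u$ is convex in $u$. So the $\zeta$ average of the first term in parentheses is at least $\frac34\overline{A_u}$. Also $\E_\zeta B_{u+\delta\zeta}\le2B_u+2N/M$. We absorb the logarithms by Eq.~(\ref{eq:log}), with $\kappa$ a small multiple of $a_{ij}$. This yields
\begin{equation}\label{eq:step2}
\mathcal Q(u)\le C\big[M\overline{B_u}+N(1+H_i)+(Y_0)_+\big],\qquad\E_\sP e^{Y_0}\le1 .
\end{equation}

\emph{Step 3: the error of one regression.} Define
\[
\mathcal Y_i=Z_i+(Y_0-\log R)_++\sum_ll\,(Y_l-\log R)_+,\qquad
\mathcal X_i=N(1+H_i)^2+N\overline{\psi_i}+\mathcal Y_i .
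\]
The subtracted terms total at most $(1+2L)\log R\le CN$.

Let $u=w^i-\theta_i$, so that $|u|\le2K$ and $F(u)\le1$. With $y=u\cdot\sigma$ we have $F(u)-2F(u/2)=M\overline\Gamma$, where
\begin{equation}\label{eq:gap}
\Gamma=\log\Big[1+\frac{\sinh^2(y/2)}{\cosh^2(x_i+y/2)}\Big]\ge c\min(y^2,1)\max\{\sech^2x_i,\sech^2(x_i+y)\}.
\end{equation}
The inequality follows from $\cosh(a+b)\le2\cosh a\cosh b$. Equation~(\ref{eq:step1}) at $u/2$ gives $M\overline\Gamma\le C\epsilon\mathcal Q(u)+C_\epsilon\mathcal X_i$. Equation~(\ref{eq:step2}) gives $\mathcal Q(u)\le C(M\overline\Gamma+\mathcal X_i)$. For a small fixed $\epsilon$ we conclude that
\begin{equation}\label{eq:row}
M\overline\Gamma+M\sum_ja_{ij}(w^i_j-\theta_{ij})^2\le C\mathcal X_i .
\end{equation}

\emph{Step 4: assembling the rows.} Call a snapshot faulty for $i$ if
\[
|w^i\cdot\sigma-x_i|>1\quad\text{and}\quad\min(|x_i|,|w^i\cdot\sigma|)\le H_i+1 .
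\]
Call $i$ good if at most $10\%$ of the snapshots are faulty, and bad otherwise. By Eqs.~(\ref{eq:gap}) and~(\ref{eq:row}), a bad $i$ has $e^{2H_i}\mathcal X_i/M\ge c$.

A good $i$ has $\hat H_i\le H_i+1$, and hence $|x_i|\le\hat H_i+1$ in at least $70\%$ of the snapshots. If $j\prec i$ are both good, then $|x_j|\le H_i+2$ and $|x_i|\le H_i$ hold together in at least $60\%$ of the snapshots. Thus $a_{ij}\ge ce^{-4H_i}$ for such pairs.

Compare the triangular matrix of the estimator with $\theta_{ij}\one\{j\prec i\}$. After rescaling, each bad column contributes at most $4K^2$ to the squared error. In the good columns, rescaling is a projection and does not increase the error. Before rescaling, each row contributes at most $4K^2$. Using Eq.~(\ref{eq:row}) for the good rows, we find
\[
\|\hat\theta-\theta\|_F^2\le C\sum_i\min(1,e^{4H_i}\mathcal X_i/M).
\]
If $e^{8H_i}\ge R$, the $i$th term is at most $1=g(H_i)$. Otherwise it is at most
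\[
Ce^{8H_i}/R+\overline{\psi_i^2}/R+\sqrt R\,\mathcal Y_i/M .
\]
Since $\psi_i^2\le\min(R,2e^{|x_i|/2})$, Eq.~(\ref{eq:quant}) gives
\begin{equation}\label{eq:assembled}
\|\hat\theta-\theta\|_F^2\le C\sum_i\overline{g(x_i)}+\frac{C\sqrt R}M\sum_i\mathcal Y_i .
\end{equation}

\emph{Step 5: the remainder.} Let $A_i=\ell_i(\theta_i)\one\{|x_i|>L\}$. Pointwise, $\sum_iA_i\le3KN$. The quantity $E_i\ell_i(\theta_i)$ is the entropy of a spin in the field $x_i$, so $E_iA_i\le Ce^{-L}\le CR^{-2}$. Equation~(\ref{eq:compare}), applied to each $E_i$ with a constant $B$, gives $\sum_iA_i\preceq CN(R^{-2}+\cL)$.

By Lemma~\ref{lem:transfer}(b) with $b=CN$ and the entropy inequality, $\E_\sQ\sum_iZ_i\le CN(MR^{-2}+D)$. Together with Eq.~(\ref{eq:entropy}), this shows that the last term of Eq.~(\ref{eq:assembled}) has mean at most $C(N/R+D\log R/\sqrt R)$. As $g\ge1/R$, Proposition~\ref{prop:det} follows. \qed

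\subsection{Free energy cost of freezing}

We prove Theorem~\ref{thm:upper}. The first step extends the one-spin cavity bound of Ref.~\cite{CK} to sets of neurons. For some $c_0>0$ and every set $S$,
\begin{equation}\label{eq:cavity}
\E\Big[\one_\cG\,\Pi\big(e^{c_0\sum_{i\in S}x_i^2}\big)\Big]\le C^{|S|}.
\end{equation}
To see this, let $x_i'=\sum_{j\notin S}\theta_{ij}\sigma_j$, and let $\Pi'$ be the Gibbs measure with $S$ removed. On $\cG$ we have $\sum_{i\in S}(x_i-x_i')^2\le K^2|S|$, and the interaction inside $S$ is at most $K|S|/2$ in absolute value. Sum over $\sigma_S$ and use $\cosh\ge1$ in the normalization. This gives
\[
\Pi\big(e^{c_0\sum_{i\in S}x_i^2}\big)\le C^{|S|}\,\Pi'\Big(\prod_{i\in S}e^{2c_0x_i'^2}\cosh x_i'\Big).
\]
Now enlarge $\cG$ to the event $\|\Xi_{S^c}\|^2\le K_0N$, and fix the spins and the disorder outside $S$. The $x_i'$ are then independent, centered and subgaussian with variance proxy $\beta^2(K_0+1)$. This proves Eq.~(\ref{eq:cavity}) for small $c_0$.

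Outside $\cG$ we have $\Delta^2\le C$, which contributes at most $Ce^{-cN}\le C/M$. On $\cG$ we have $\Delta^2\le C/N$, so we may assume that $R$ exceeds a large constant. Put $\lambda=c_0\log^2R/512$. Then
\[
e^{\lambda g(x)}-1\le C\lambda R^{-1}e^{c_0x^2}.
\]
Indeed, if $\lambda g\le1$, the left side is at most $2\lambda e^{8|x|}/R$. If $\lambda g>1$, then $e^{8|x|}\ge R/\lambda\ge\sqrt R$, so $c_0x^2\ge2\lambda\ge\lambda+\log R$.

Expand $\prod_i[1+(e^{\lambda g(x_i)}-1)]$ over subsets and apply Eq.~(\ref{eq:cavity}). By Jensen's inequality,
\[
\E\Big[\one_\cG\log\Pi\big(e^{\lambda\sum_ig(x_i)}\big)\Big]\le\log(1+C\lambda/R)^N\le C\lambda N/R .
\]
The law of each snapshot has relative entropy at most $D$ with respect to $\Pi$. The entropy inequality therefore gives
\[
\E\Big[\one_\cG\sum_i\overline{g(x_i)}\Big]\le\frac{CN}R+\frac{Nf}\lambda .
\]
Insert this in Eq.~(\ref{eq:det}), use $\log R/\sqrt R\le C/\log^2R$, and divide by $\beta^2N(N-1)$. \qed

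\subsection{Valleys with many frozen neurons}

To prove Theorem~\ref{thm:trap} we start from gapped states, in which the stabilities $\sigma_j(J\sigma)_j$ are bounded below by a positive constant. Such states were studied for the Hopfield network in Ref.~\cite{TA}. For the SK model they were obtained in Refs.~\cite{MSS,DGZ} by the second moment method, using log-concavity as in Ref.~\cite{GL} and a numerical verification. Sellke~\cite{Sellke} showed that they trap the dynamics, and we use his barrier argument below. We need many gapped states but only a small gap. In that case the second moment can be checked by hand.

\begin{lemma}\label{lem:gapped}
Let $W$ be a symmetric $n\times n$ matrix with independent centered Gaussian entries, of variance $1/n$ off the diagonal and $2/n$ on it. There are $\gamma,s>0$ such that, with probability $e^{-o(n)}$, at least $e^{sn}$ configurations satisfy $\sigma_j(W\sigma)_j\ge\gamma$ for all $j$.
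\end{lemma}

\begin{proof}
For standard Gaussians $Z,Z'$ with correlation $q$, let
\[
p(q)=\Pr(Z,Z'\ge\gamma),\qquad m(q)=\E[Z\,|\,Z,Z'\ge\gamma],\qquad m_0=m(0).
\]
Let $\mathcal N$ count the configurations whose stabilities are all at least $\gamma$ and have average within $n^{-1/4}$ of $m_0$. The stabilities have covariance $I+\one\one^T/n$. Their density relative to the standard Gaussian law is $2^{-1/2}e^{nv^2/4}$, where $v$ is their average. Hence $\E\mathcal N=e^{ns_1+o(n)}$, with
\[
s_1=\log2+\tfrac12\log p(0)+m_0^2/4 .
\]
As $\gamma\to0$, $s_1\to1/(2\pi)>1/10$. For an absolute $q_0<1$, the pairs with overlap $|q|>q_0$ contribute at most $e^{n/10}\E\mathcal N$ to $\E\mathcal N^2$.

Let $|q|\le q_0$. Split the sites into the blocks where the two configurations agree and disagree, of sizes $a_\pm n$ with $a_\pm=(1\pm q)/2$. The two stabilities at $j$ are $X_j+Y_j$ and $X_j-Y_j$. Here $X_j$ comes from the block of $j$, and $Y_j$ from the other block. Their law differs in two ways from that of independent Gaussians of variances $a_\pm$ and $a_\mp$.
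\begin{itemize}
\item There is a density $\frac12e^{n(v_+^2+v_-^2)/4}$, where $v_\pm$ are the block averages of $X$.
\item The two block sums of $Y$ coincide.
\end{itemize}
On the event that both configurations are counted, the block averages of $Y$ are $O(n^{-1/4})$. They are independent of $X$ and of the centered $Y_j$. We may therefore resample them independently, at the price of a constant factor and a decrease of $\gamma$ by $O(n^{-1/4})$. On the same event $a_+v_++a_-v_-=m_0+o(1)$. So we may also insert the factor $e^{-nm_0(a_+v_++a_-v_--m_0)}$, at a cost $e^{o(n)}$.

The constraint $X_j\ge\gamma+|Y_j|$ has probability $p(\pm q)$ and is convex. Conditioned on it, $X_j$ has variance at most $a_\pm$ under every exponential tilt, by the Brascamp--Lieb inequality~\cite{BL}. The Laplace transform of $v_\pm$ is thus at most that of a Gaussian with mean $m(\pm q)$ and variance $1/n$. Since $e^{nv^2/4}$ is a positive mixture of exponentials, we may substitute this Gaussian. The pairs with overlap $q$ then contribute at most $2^ne^{nG(q)+o(n)}$, where
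\[
G(q)=m_0^2+\sum_\pm\Big[a_\pm\log\frac{p(\pm q)}{a_\pm}+\big(m(\pm q)-a_\pm m_0\big)^2-\frac{m(\pm q)^2}2\Big].
\]
Note that $G(0)=2s_1-\log2$.

Consider $\gamma=0$, and write $q=\sin(\pi r/2)$ and $h=1-r^2$. Then
\[
p(\pm q)=\frac{1\pm r}4,\qquad m(\pm q)=\sqrt{\frac2\pi}\,\frac{1\pm q}{1\pm r}.
\]
The Hermite interpolant of $\sin(\pi r/2)$ with nodes $0,1,1,-1,-1$ is $r+rh/2$. The fifth derivative lies in $[0,9.6]$ on $[-1,1]$. Hence $q=r+\kappa rh$ with $\frac12\le\kappa\le\frac12+0.08h$. By Jensen's inequality the logarithmic terms in $G$ are largest at $q=0$. Substituting $(1\pm q)/(1\pm r)=1\pm\kappa r(1\mp r)$ in the other terms gives
\[
G(q)-G(0)\le\frac{r^2}\pi\big[(2\kappa-1)^2+\kappa h(2+\kappa h-6\kappa)\big]\le-\frac{r^2h}{5\pi}.
\]
So $0$ is the unique maximizer on $[-q_0,q_0]$, and $G''(0)<0$. The function $G$ is even in $q$ and smooth in $(q,\gamma)$, so $0$ remains the maximizer for small $\gamma>0$. Thus $\E\mathcal N^2\le e^{o(n)}(\E\mathcal N)^2$, and the Paley--Zygmund inequality completes the proof.
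\end{proof}

We next select a nearly gapped state that exerts a large field on a prescribed group of neurons. Let $W=J/\sqrt\alpha$. Fix a set $\mathcal F$ of $k\le N/2$ neurons, with complement $\mathcal B$. Let $\varphi:\mathbb R\to[0,1]$ be smooth, equal to $1$ below $\gamma/4$ and to $0$ above $\gamma/2$. For $\varsigma\in\{\pm1\}^{\mathcal B}$ put
\[
\Lambda(\varsigma)=\sqrt{N/k}\sum_{i\in\mathcal F,\,j\in\mathcal B}W_{ij}\varsigma_j,\qquad
U(\varsigma)=\sum_{j\in\mathcal B}\varphi\big(\varsigma_j(W_{\mathcal{BB}}\varsigma)_j\big),\qquad
\Psi=\max_\varsigma(\Lambda-\lambda U),
\]
where $\lambda>0$ is now a free parameter.

\begin{lemma}\label{lem:select}
There is an absolute $c_1>0$ such that, for each $\lambda$ and all $\alpha\ge\alpha_0(\lambda)$, $\Pr(\Psi\ge c_1N)\to1$ uniformly in $k$.
\end{lemma}

\begin{proof}
Constants $C$ in this proof depend only on $\lambda$. First replace $W$ by the Gaussian matrix of Lemma~\ref{lem:gapped}, of size $N$. Then $\Lambda=z\cdot\varsigma$, where $z$ is a standard Gaussian vector independent of $W_{\mathcal{BB}}$.

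With probability $e^{-o(N)}$ there are at least $e^{sN/2}$ configurations with $U=0$. By the Sauer--Shelah lemma~\cite{Ver}, they realize all sign patterns on a set $S$ whose size is at least an absolute constant times $N$. Choose one with $\varsigma_S=\operatorname{sign}z_S$, without looking at the rest of $z$. This shows that $\Psi\ge4c_1N$ with probability $e^{-o(N)}$, for an absolute $c_1$.

The maximum $\Psi$ is a $C\sqrt N$-Lipschitz function of the underlying standard Gaussians. Gaussian concentration gives $\E\Psi\ge4c_1N-o(N)$. Deleting the diagonal changes this mean by $O(\sqrt N)$.

We pass to the Hebbian matrix by Lindeberg's method, one pattern at a time. Let
\[
\Phi=c_1\log\sum_\varsigma e^{(\Lambda-\lambda U)/c_1},\qquad\text{so that}\quad0\le\Phi-\Psi\le c_1N .
\]
Both matrices are sums of $P$ independent centered increments $X$ with the same covariance. The off-diagonal entries of $X$ are $\xi_i^\mu\xi_j^\mu/\sqrt{PN}$ in one case and Gaussian in the other. Condition on all increments but one, and let $\av\cdot$ be the average over $\varsigma$ with the weights that they define in $\Phi$. Adding $X$ changes $\Phi$ by $c_1\log\av{e^T}$, where $T(\varsigma)$ is the change of the exponent.

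By Taylor's formula $T=T_1+T_2+T_3$, with the following properties.
\begin{itemize}
\item $T_1$ is a sum of two forms $a^TXa'$ with $|a|,|a'|\le C\sqrt N$.
\item $T_2$ is quadratic in $X$.
\item With $d=|X_{\mathcal{BB}}\varsigma|$, we have $|T_2|+|T_3|\le Cd^2$ and $|T_3|\le Cd^3$.
\end{itemize}
For a Hebbian increment, $a^TXa'=[(a\cdot\xi^\mu)(a'\cdot\xi^\mu)-a\cdot a']/\sqrt{PN}$ and $d^2\le(|\xi^\mu_{\mathcal B}\cdot\varsigma|+1)^2/P$. So the subexponential norms of $T_1$ and $d^2$ are at most $C\alpha^{-1/2}$ and $C\alpha^{-1}$. For a Gaussian increment the same bounds follow from the variances.

The second-order cumulant expansion of $\log\av{e^T}$ has remainder at most $C\av{|T|^3e^{|T|}}\av{e^{|T|}}$. For large $\alpha$, H\"older's and Jensen's inequalities therefore give
\[
\E\log\av{e^T}=\E\big[\av{T_1+T_2}+\tfrac12\av{T_1^2}-\tfrac12\av{T_1}^2\big]+O(\alpha^{-3/2}).
\]
The main term depends only on the covariance of $X$. The $P$ replacements thus change $\E\Phi$ by at most $CN/\sqrt\alpha\le c_1N$.

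Finally, $|\log\av{e^T}|\le\av{e^{|T|}}-1$ has second moment at most $C/\alpha$. By the Efron--Stein inequality, $\Var\Phi\le CN$. Hence $\Phi\ge2c_1N$ with probability $1-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trap}]
\emph{The valley.} Let $\alpha\ge1$ and fix a small $\epsilon>0$. There is an absolute $C_1$ such that the following event $\cG'$ has exponentially small failure probability: $\|W\|\le C_1$, and
\[
v^TWv\le C_1\epsilon^{3/2}\sqrt{\log(1/\epsilon)}\,N
\]
for all $v\in\{0,\pm1\}^N$ with $\lfloor\epsilon N\rfloor$ nonzero entries. The first bound is the standard one for sample covariance matrices~\cite{Ver}. The second follows from Bernstein's inequality for $\sum_\mu[(v\cdot\xi^\mu)^2-|v|^2]$ and a union bound.

Let $\mathcal A=\{\Psi\ge c_1N,\ \|\Xi_{\mathcal B}\|^2\le K_0N\}$, and let $\varsigma^*$ attain $\Psi$, with a fixed rule for ties. Let $\Omega$ consist of the $\sigma$ for which $\sigma_{\mathcal B}$ is within Hamming distance $\lfloor\epsilon N\rfloor$ of $\varsigma^*$. Let $\partial\Omega$ be the part at exactly that distance, and let $\nu=\Pi(\cdot\,|\,\Omega)$. Both $\mathcal A$ and $\Omega$ depend only on $\Xi_{\mathcal B}$ and $\sum_{i\in\mathcal F}\xi_i$.

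On $\mathcal A\cap\cG'$ we have $c_1N\le\Lambda(\varsigma^*)\le C_1N$, and $U^*=U(\varsigma^*)\le C_1N/\lambda$. At most $U^*$ stabilities of $\varsigma^*$ lie below $\gamma/4$, and their absolute values sum to at most $C_1\sqrt{U^*N}$. In passing from a configuration with $\sigma_{\mathcal B}=\varsigma^*$ to one in $\partial\Omega$, the change of $\sigma^TW\sigma/2$ is therefore at most
\[
-\frac\gamma2(\lfloor\epsilon N\rfloor-U^*)+2C_1\sqrt{U^*N}+2C_1\epsilon^{3/2}\sqrt{\log(1/\epsilon)}\,N+3C_1\sqrt{kN}.
\]
The last term bounds the interactions involving $\mathcal F$. Choose $\epsilon$ small, then $\lambda$ large, which fixes $\alpha_0$. For small $k/N$ the change is at most $-\gamma\epsilon N/4$. With $b_0=8/(\gamma\epsilon)$ we get $\nu(\partial\Omega)\le2^Ne^{-2N}\le e^{-N}$.

The chain that rejects moves out of $\Omega$ has stationary law $\nu$. It agrees with the true chain until it visits $\partial\Omega$. The two thus agree throughout the record, except with probability $\tau MNe^{-N}$.

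For small $\epsilon$ and $k/N$, every $\sigma\in\Omega$ also satisfies
\begin{equation}\label{eq:meanfield}
\frac1k\sum_{i\in\mathcal F}x_i\ge\beta\sqrt\alpha\Big[(c_1-2C_1\sqrt\epsilon)\sqrt{N/k}-C_1\Big]\ge\frac{c_1\beta}2\sqrt{\alpha N/k}.
\end{equation}
Let $k$ be the largest even integer not exceeding $c_1^2\beta^2\alpha N/(9\log^2R)$. The right side of Eq.~(\ref{eq:meanfield}) is then at least $\frac32\log R$. The assumed range of $R$ makes $k/N$ as small, and $k$ as large, as we need.

\emph{Freezing.} Take distinct $i,i'\in\mathcal F$, and condition on $\xi_i+\xi_{i'}$ and on all other rows. This fixes $\Omega$ and $J_{ii'}$. Put
\[
\chi=\frac\beta{2N}(\xi_i-\xi_{i'})\cdot\sum_{j\ne i,i'}\xi_j\sigma_j .
\]
Then $\nu\propto e^{(\sigma_i-\sigma_{i'})\chi}\nu_0$, where $\nu_0$ is fixed by the conditioning and symmetric in $\sigma_i,\sigma_{i'}$. By this symmetry the normalization is at least $1$. Since $|x_i-x_{i'}-2\chi|\le2\alpha\beta$,
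\[
\nu(e^{2|x_i-x_{i'}|})\le C\nu_0(e^{6|\chi|}).
\]
If the matrix of the other rows has squared norm at most $K_0N$, then for each $\sigma$ the variable $\chi$ is subgaussian with variance proxy $\beta^2K_0$. Hence $\E[\one_\cG\,\nu(e^{2|x_i-x_{i'}|})]\le C$. Average over $i'$, and use Jensen's inequality and Eq.~(\ref{eq:meanfield}). We obtain
\begin{equation}\label{eq:frozen}
\E\big[\one_{\mathcal A\cap\cG\cap\cG'}\,\nu(e^{-2x_i})\big]\le CR^{-3}\qquad(i\in\mathcal F).
\end{equation}
An update of neuron $i$ gives $-1$ with probability at most $e^{-2x_i}$. Since $\Omega$ does not constrain $\sigma_i$, we also have $\nu(\sigma_i=-1)\le\nu(e^{-2x_i})$.

\emph{Information.} Split $\mathcal F$ into fixed pairs. Give the estimator the side information $\mathcal S$, consisting of $\Xi_{\mathcal B}$ and the sum of the two rows in each pair. This determines $\mathcal A$. What remains unknown is one independent uniform sign for each pair and each pattern on which the pair disagrees. Let $I_{\mathcal S}$ be the conditional mutual information between these signs and the full trajectory, and let $\mathcal I=\E[\one_{\mathcal A}I_{\mathcal S}]$.

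Mutual information is at most the mean relative entropy to any reference law determined by $\mathcal S$. Our reference process starts from the uniform law. It updates neurons in $\mathcal B$ as if all spins in $\mathcal F$ were $+1$, and it sets an updated neuron in $\mathcal F$ to $-1$ with probability $R^{-2}$. By the chain rule, the relative entropy has the following contributions.
\begin{itemize}
\item The initial state costs at most $N\log2$.
\item An update in $\mathcal B$ costs at most half the squared difference of the two fields. The sum of these costs over sites is at most $2\|\theta\|^2\,\#\{i\in\mathcal F:\sigma_i=-1\}$.
\item An update of $i\in\mathcal F$ costs at most $2\min(1,e^{-2x_i})\log R+2R^{-2}$.
\end{itemize}
By Eq.~(\ref{eq:frozen}), $N$ updates of the restricted chain cost at most $CkR^{-2}$ on average on $\mathcal A\cap\cG\cap\cG'$. A failure of $\cG\cap\cG'$ or of the coupling has exponentially small probability. Each update costs at most $CN^2$, and there are $e^{O(\sqrt N)}$ updates, so these failures contribute $o(1)$. Thus $\mathcal I\le CN(1+k/R)$.

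The unknown signs are independent, so their individual mutual informations with the trajectory sum to at most $I_{\mathcal S}$. By Pinsker's inequality, their squared posterior means have expected sum at most $2I_{\mathcal S}$. Each sign occurs twice in $\Xi_{\mathcal F}$, and $J_{\mathcal{FB}}=\Xi_{\mathcal F}\Xi_{\mathcal B}^T/N$. On $\mathcal A$, the trajectory therefore lowers the expected total variance of the entries of $J_{\mathcal{FB}}$ by at most $4K_0\mathcal I/N$.

With probability $1-o(1)$, the event $\mathcal A$ holds and each pair disagrees on at least $P/3$ patterns. The total variance given $\mathcal S$ alone is then at least $k(N/2)(P/3)/N^2=\alpha k/6$. Hence every estimator has
\[
\E\|\hat J-J\|_F^2\ge\frac{\alpha k}7-C\Big(1+\frac kR\Big)\ge\frac{\alpha k}8\ge\frac{cN}{\log^2R}.\qedhere
\]
\end{proof}

\subsection{Limits on other ways of sampling}

It remains to prove Proposition~\ref{prop:lower}, for which standard arguments suffice.

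For (a), we may assume that the estimator is deterministic. Let $A$ be its Frobenius projection on the symmetric matrices with zero diagonal and $\|A\|\le2K_0$. On $\cG$ this does not increase the error, and the complement of $\cG$ contributes $O(1)$ to $\E\|A-J\|_F^2$.

For a fixed such $A$ and small $t$, the Hanson--Wright bound~\cite{Ver} gives $\E e^{t\xi^TA\xi}\le e^{Ct^2\|A\|_F^2}$ for a uniform sign vector $\xi$. So for small $c$,
\[
\E\exp\big[cN(2\operatorname{tr}AJ-\|A\|_F^2)\big]\le1 .
\]
The estimator takes at most $2^{MN}$ values. The maximum of $2\operatorname{tr}AJ-\|A\|_F^2$ over these values thus has mean at most $CM$. Since $\E\|J\|_F^2=\alpha(N-1)$, part (a) follows.

For (b), give $\eta_{ij}$ the density $\sqrt M\cos^2(\pi\sqrt M\eta/2)$ on $|\eta|\le M^{-1/2}$. Its Fisher information is $\pi^2M$. Given all the other disorder, the Fisher information of the samples about $\eta_{ij}$ is $M\beta^2\Var_\Pi(\sigma_i\sigma_j)\le M\beta^2$. By the van Trees inequality~\cite{vT}, the mean squared error of each coupling is at least the reciprocal of the sum of these two informations. \qed

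\section{Conclusion}
\label{sec:conc}

The couplings of a Hopfield network can be inferred from order $N$ snapshots of one Glauber trajectory, at any positive temperature and load and from any initial state. For large networks, the poor reconstruction from confined data reported in Ref.~\cite{Huang} is therefore not an intrinsic limit. What limits the accuracy is the freezing of individual neurons, and freezing costs free energy. Valleys close to equilibrium give $\Delta=O(M^{-1/2})$, whereas the worst valleys give a relative error of order $1/\log(M/N)$.

Our constants grow quickly with $\beta$, so the bounds make no numerical prediction for the size $N=125$ of Ref.~\cite{Huang}. We have also not analyzed susceptibility propagation itself. The upper bound holds at all loads, but the matching valleys are constructed only at high load, and we do not claim that a quench finds them. Locating the error after a quench between the two rates remains open. By Eq.~(\ref{eq:main}), any bound on the residual free energy of the aging dynamics gives a bound on that error.

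\end{document}
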